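\documentclass[12pt]{amsart}
\usepackage[top=25mm,bottom=25mm,left=28mm,right=28mm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}
\newtheorem*{prob}{Problem}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{\operatorname*{Av}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
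\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fv}{\mathfrak v}
\newcommand{\bt}{\mathbf t}
\newcommand{\bc}{\mathbf c}
\newcommand{\ep}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HK}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title[Infinite product sets in groups of polynomial growth]{Polynomial Furstenberg joinings and infinite product sets in groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, the polynomial Furstenberg joining of Huang, Shao and Ye is carried over to actions of nilpotent groups and is used to find infinite configurations in dense subsets of these groups. It is proved that if $A$ has positive upper Banach density in an infinite finitely generated group of polynomial growth, then for every $k\in\N$ there are an element $t$ and distinct elements $b_1,b_2,\ldots$ such that
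$$t\,b_{i_1}b_{i_2}\cdots b_{i_r}\in A\qquad\text{whenever } i_1<i_2<\cdots<i_r \text{ and } 1\le r\le k.$$
This extends both the density finite sums theorem of Kra, Moreira, Richter and Robertson, which concerns the integers, and the theorem of Charamaras and Mountakis for these groups, which concerns $k=2$.

The main ingredient is that, for an ergodic nilpotent action, the limit of the averages of $f_1(gx)f_2(g^2x)\cdots f_k(g^kx)$ over the group is a continuous function on a topologically distal factor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $\N=\{1,2,\ldots\}$, all functions are real valued, all probability spaces are Lebesgue, and $\sigma$-algebras are taken modulo null sets. A {\em measure-preserving system} (m.p.s.) $(X,\mu,G)$ is a measure-preserving left action of a countable group $G$, and $G$ acts on functions by $(gf)(x)=f(g^{-1}x)$. A {\em topological dynamical system} (t.d.s.) is an action by homeomorphisms on a compact metric space. The {\em upper Banach density} of a subset $A$ of an amenable group is the supremum of $\limsup_N|A\cap\Phi_N|/|\Phi_N|$ over all left F{\o}lner sequences $\{\Phi_N\}$.

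\subsection{Infinite sumsets and product sets}

By Hindman's theorem, one cell of any finite partition of $\N$ contains all finite sums of some infinite set. An example of Straus shows that a set of positive density need not contain such a configuration, even after a shift. Erd\H{o}s asked what survives if the number of summands is bounded. Moreira, Richter and Robertson \cite{MRR} found a sumset $B+C$ of two infinite sets in every set of positive density. Kra, Moreira, Richter and Robertson then settled the $B+B+t$ conjecture \cite{KMRR24} and proved the {\em density finite sums theorem} \cite{KMRR26}: if $A\subseteq\N$ has positive upper Banach density and $k\in\N$, then a shift of $A$ contains all sums of at most $k$ distinct elements of some infinite set.

The survey \cite{KMRR25} raises the question of extending such results to other amenable groups. Some restriction on the group is needed even for two factors \cite{Ack}. Charamaras and Mountakis \cite{CM} obtained the pattern $\{tb_i\}\cup\{tb_ib_j:i<j\}$ in a class of groups which includes the finitely generated virtually nilpotent ones. Three summands in abelian groups were treated by Ackelsberg and Jamneshan \cite{AJ}. To the best of our knowledge the following has remained open, already for $k=3$ in the discrete Heisenberg group.

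\begin{prob}
Does the density finite sums theorem hold, for every $k$, in finitely generated nilpotent groups?
\end{prob}

\subsection{The Furstenberg joining of a nilpotent action}

The natural object for this problem is the measure $\mu^{(k)}$ on $X^{k+1}$ given by
\begin{equation}\label{eq:intro}
\int f_0\otimes\cdots\otimes f_k\,d\mu^{(k)}=\lim_{N\to\infty}\frac1{|\Phi_N|}\sum_{g\in\Phi_N}\int_X f_0(x)f_1(gx)\cdots f_k(g^kx)\,d\mu(x).
\end{equation}
For $G=\Z$ it is invariant under $\mathrm{id}\times T\times\cdots\times T^k$, and this invariance is what gives control by nilfactors. If $G$ is not abelian, then $g\mapsto(1,g,\ldots,g^k)$ is only a polynomial map, and the invariance is lost. The limit exists by \cite{W,ZK}, but those results do not describe it. Characteristic factors for nilpotent actions were found by Bergelson and Leibman \cite{BL02} for two linear iterates, and by Koutsogiannis, Kuca and Sun \cite{KKS} for $2$-step groups and iterates of distinct degrees. Neither result covers \eqref{eq:intro}.

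Huang, Shao and Ye \cite{HSY} met the same loss of invariance for polynomial iterates of one transformation. Their remedy was to record all translates of the polynomials at once. This produces a joining on a sequence space with a genuine group action, and they showed that its shift is Bernoulli relative to the nilfactor. We follow this idea. Our joining has one coordinate for every polynomial map of bounded degree into $G$, and it carries an action of a larger nilpotent group.

\subsection{Main results}

\begin{thmx}\label{thmA}
Let $G$ be an infinite finitely generated group of polynomial growth, let $A\subseteq G$ have positive upper Banach density, and let $k\in\N$. Then there are $t\in G$ and distinct $b_1,b_2,\ldots\in G$ such that
$$t\,b_{i_1}b_{i_2}\cdots b_{i_r}\in A\qquad\text{for all } 1\le r\le k \text{ and } i_1<i_2<\cdots<i_r.$$
\end{thmx}

For example, in the Heisenberg group with law $(u,v,w)(u',v',w')=(u+u',v+v',w+w'+uv')$, a left translate of $A$ contains all the points
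$$\Big(\sum_{i\in I}u_i,\ \sum_{i\in I}v_i,\ \sum_{i\in I}w_i+\sum_{i,j\in I,\ i<j}u_iv_j\Big),\qquad 1\le|I|\le k,$$
for some infinite sequence $(u_i,v_i,w_i)$. Theorem \ref{thmA} cannot be obtained by working inside an abelian subgroup; see Remark \ref{rem:sub}.

The ergodic input is the next theorem. Standard groups and the limit $\Av$ are defined in Section \ref{sec:pre}. Every finitely generated group of polynomial growth has a standard subgroup of finite index.

\begin{thmx}\label{thmB}
Let $G$ be a standard nilpotent group and let $(X,\mu,G)$ be ergodic. For $f_i,f_i'\in L^\infty(\mu)$, $1\le i\le k$, put
$$D(x)=\Av_{g,h\in G}\ \prod_{i=1}^kf_i(g^ix)\,f_i'(hg^ix).$$
Then there are a distal t.d.s. $(Z,G)$, an equivariant measurable map $\pi:X\to Z$ and $\phi\in C(Z)$ such that $D=\phi\circ\pi$ almost everywhere.
\end{thmx}

The proof has three parts.
\begin{itemize}
\item[$\blacklozenge$] In the polynomial Furstenberg joining, a limit function is determined by its future under a suitable shift (Theorem \ref{thm:local} and Lemma \ref{lem:det}).
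\item[$\blacklozenge$] A function orthogonal to the nilfactor is orthogonal to the future of that shift (Lemma \ref{lem:CS}).
\item[$\blacklozenge$] On the nilfactor the limit is continuous (Section \ref{sec:nil}).
\end{itemize}

Several ideas are borrowed. Playing a deterministic process against a shift with no memory comes from Frantzikinakis and Host \cite{FH} and from \cite{HSY}. Processes indexed by group-valued sequences were used by Austin \cite{Au} to reprove Walsh's theorem. Proposition \ref{prop:indep} is close to Leibman's structure theory for nilpotent actions \cite{L98}. The induction in Section \ref{sec:prod} follows the method of progressive measures of \cite{KMRR26}, and lifting a point to a distal factor goes back to Host and Kra \cite{HK09}. What we add is the maximality argument of Theorem \ref{thm:local}, and a proof of progressiveness that uses nothing but the continuity in Theorem \ref{thmB}.

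\subsection{Organization of the paper}

Section \ref{sec:pre} collects notation and known results. Section \ref{sec:inv} studies invariant $\sigma$-algebras of an abstract nilpotent action. In Section \ref{sec:join} we construct the joining and identify a characteristic factor. Theorem \ref{thmB} is proved in Section \ref{sec:nil} and Theorem \ref{thmA} in Section \ref{sec:prod}. We close with some questions.

\section{Preliminaries}\label{sec:pre}

\subsection{Nilpotent groups}

We refer to \cite{Seg} for the facts in this subsection. Let $\Gamma$ be finitely generated, torsion-free and nilpotent, and let $\mathfrak g$ be its rational Mal'cev Lie algebra, so that $\Gamma\subseteq\exp\mathfrak g$. Every subgroup of $\Gamma$ is subnormal. A subgroup $L$ is {\em isolated} if $\gamma^n\in L$ with $n\in\N$ implies $\gamma\in L$. The isolated subgroups are the groups $\Gamma\cap\exp\mathfrak l$ with $\mathfrak l$ a subalgebra, and $\dim\mathfrak l$ is called the {\em rank}. Every subgroup has finite index in an isolated one. We record two consequences.
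\begin{itemize}
\item[(N1)] A proper inclusion of isolated subgroups strictly increases the rank.
\item[(N2)] If $L$ is isolated and $\phi:\Z^m\to\Gamma$ has polynomial logarithm, then $\phi^{-1}(L)$ is the common zero set of some polynomials. In particular, for $\tau,\rho\in\Gamma$ the set $\{n:\tau^n\rho\tau^{-n}\in L\}$ is finite or equal to $\Z$.
\end{itemize}

Choose a basis of $\mathfrak g$ adapted to the lower central series, with weights $w_1\le\cdots\le w_d$, and multiply it by a sufficiently divisible integer. Then the exponentials of its integer combinations form a subgroup $G$ of finite index in $\Gamma$. In these coordinates $G=\Z^d$, $g^n=ng$, and
\begin{equation}\label{eq:law}
(gh)_i=g_i+h_i+Q_i(g,h).
\end{equation}
Here $Q_i$ has integer coefficients and weighted degree at most $w_i$, and each of its monomials involves both $g$ and $h$. We call such a group {\em standard}. By Gromov's theorem \cite{Gr}, every finitely generated group of polynomial growth has a standard subgroup of finite index.

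Let $G$ be standard. For $q\in\N$ the set $G(q)=q\Z^d$ is a normal subgroup whose cosets are the congruence classes modulo $q$. The boxes
$$\Psi_N=\{g:|g_i|\le N^{w_i}\text{ for all }i\}$$
form a F{\o}lner sequence for addition and for left and right multiplication.

A map $\Z^m\to G$ is {\em polynomial} if its coordinates lie in $\Z[t_1,\ldots,t_m]$. Such maps are polynomial in the sense of \cite{ZK,L05}. Let $\cP(\Z^m)$ be the set of those whose $i$-th coordinate has degree at most $w_i$. By \eqref{eq:law} it is a group under pointwise multiplication. It is finitely generated, torsion-free, nilpotent and stable under integer affine substitutions, and the coefficients of the polynomials are logarithmic coordinates on it.

Call a bijection of $\Z^m$ {\em triangular} if it is a composition of maps each of which adds to one coordinate an integer polynomial in the others. By \eqref{eq:law}, left and right multiplications in $G$ and in $\cP(\Z^m)$ are triangular.

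\subsection{Polynomial ergodic theorems}

We write $\E_{s\in\Phi}$ for the mean over a finite set $\Phi$.

\begin{thm}[Walsh \cite{W}; Zorin-Kranich {\cite[Theorem 1.1]{ZK}}]\label{thm:walsh}
Let $(X,\mu,G)$ be an m.p.s. with $G$ standard, let $\fu_j:\Z^m\to G$ be polynomial and let $f_j\in L^\infty(\mu)$, $1\le j\le\ell$. Then $\E_{\bt\in\Phi_N}\prod_j\fu_j(\bt)f_j$ converges in $L^2(\mu)$ for every F{\o}lner sequence $\{\Phi_N\}$ of $\Z^m$, and the limit does not depend on the sequence.
\end{thm}

We denote this limit by $\Av_\bt\prod_j\fu_j(\bt)f_j$. Independence of the F{\o}lner sequence has three consequences.
\begin{itemize}
\item[(L1)] The convergence is uniform over all translates of $\Phi_N$.
\item[(L2)] The limit may be taken in one block of variables after another, in any order. To see this, use $\Phi_N\times\Phi'_{M(N)}$ with $M(N)$ growing quickly.
\item[(L3)] The limit is unchanged by affine bijections and by triangular bijections of $\Z^m$. For the latter, average first in the coordinate that is being changed.
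\end{itemize}

Let $\cI(H)$ be the $\sigma$-algebra of $H$-invariant sets. If $G$ is ergodic, then $G(q)$ has at most $q^d$ ergodic components, all of the same measure. So by the mean ergodic theorem
\begin{equation}\label{eq:ac}
\Av_{g\in G}g^q|f|=\E\big(|f|\,\big|\,\cI(G(q))\big)\le q^d\|f\|_1.
\end{equation}

\subsection{Nilsystems and distal systems}

Let $H$ be a finitely generated nilpotent group. An {\em $H$-nilsystem} is a compact quotient $Y=\mathbf N/\Delta$ of a nilpotent Lie group by a discrete subgroup, on which $H$ acts through a homomorphism $H\to\mathbf N$. It is distal. Each orbit closure is again a nilsystem and is uniquely ergodic with its Haar measure \cite{L05,HK18}. Finite products of nilsystems are nilsystems.

\begin{thm}[Leibman \cite{L05}]\label{thm:leib}
Let $\phi:\Z^m\to\mathbf N$ be polynomial and $y\in Y$. Then $\E_{\bt\in\Phi_N}\delta_{\phi(\bt)y}$ converges weak$^*$ to the same limit for every F{\o}lner sequence. The limit is a finite convex combination of probability measures, each of which is invariant under a closed connected subgroup $M\le\mathbf N$ and carried by a compact $M$-orbit.
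\end{thm}

\begin{lem}\label{lem:lift}
Let $(X,G)$ and $(Z,G)$ be t.d.s. with $Z$ distal, and let $a\in X$. Let $\widetilde\mu$ be an ergodic measure on $X\times Z$ whose first marginal is carried by $\overline{Ga}$. Then there is $z_0\in Z$ with $\supp\widetilde\mu\subseteq\overline{G(a,z_0)}$.
\end{lem}

\begin{proof}
By ergodicity, some $(x_1,z_1)\in\supp\widetilde\mu$ has a dense orbit in $\supp\widetilde\mu$. Take a net $g_i$ with $g_ia\to x_1$ which converges to an element $p$ of the enveloping semigroup of $Z$. By Ellis's theorem this semigroup is a group of bijections. With $z_0=p^{-1}z_1$ we get $g_i(a,z_0)\to(x_1,z_1)$.
\end{proof}

\subsection{Host--Kra seminorms}

Let $H=H_0=H_1\supseteq H_2\supseteq\cdots$ be the lower central series of $H$. For a face $F$ of $\{0,1\}^m$ of codimension $c$, let $h^F\in H^{\{0,1\}^m}$ be equal to $h$ on $F$ and to $1$ elsewhere. The elements $h^F$ with $h\in H_c$ generate the cube group $H^{[m]}$. Those with $h\in H_{c+1}$ generate a normal subgroup $H_+^{[m]}$, and
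$$H^{[m+1]}=\{(g,g')\in H^{[m]}\times H^{[m]}:g^{-1}g'\in H^{[m]}_+\}.$$
The commutator of a diagonal element $(h',\ldots,h')$ with $h^F$ is $[h',h]^F$. Hence $H_+^{[m]}$ is the normal closure of the diagonal in $H^{[m]}$.

For an m.p.s. $(X,\mu,H)$ put $\mu^{[0]}=\mu$, and let $\mu^{[m+1]}$ be the relatively independent square of $\mu^{[m]}$ over $\cI(H_+^{[m]})$. Put $\HK{f}_{m,H}^{2^m}=\int f^{\otimes 2^m}d\mu^{[m]}$.

\begin{thm}[Candela--Szegedy {\cite[Chapter 5]{CS}}; Host--Kra \cite{HK05} for $H=\Z$]\label{thm:CS}
If $(X,\mu,H)$ is ergodic and $m\in\N$, then there is a factor, isomorphic to an inverse limit of $H$-nilsystems, such that $\HK{f}_{m,H}=0$ for every bounded $f$ orthogonal to it.
\end{thm}

\begin{de}
Let $G$ be standard and $(X,\mu,G)$ ergodic. A function $f$ is a {\em nilfunction} if for some $q$, on each ergodic component of $G(q)$, it is the pull-back of a continuous function under a factor map onto an ergodic $G(q)$-nilsystem. Let $\cZ$ be the $\sigma$-algebra generated by the nilfunctions.
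\end{de}

Here $q$ may be replaced by any multiple. By taking products, finitely many nilfunctions can be realized with the same $q$ and the same factor maps. As $G(q)$ is normal, the nilfunctions form a $G$-invariant algebra, closed under composition with continuous functions. The cube measures of $G(q)$ split over its ergodic components, so Theorem \ref{thm:CS} gives, for bounded $f$,
\begin{equation}\label{eq:Z}
\E(f|\cZ)=0\quad\Longrightarrow\quad\HK{f}_{m,G(q)}=0\ \text{ for all } m,q\in\N.
\end{equation}

\subsection{Relatively compact functions}

This material is classical \cite[Chapter 6]{F}. We include the proofs for the definition we use. Let $(\Omega,\lambda,\Gamma)$ be an m.p.s., let $\cC$ be a $\Gamma$-invariant $\sigma$-algebra and let $H\le\Gamma$.

A function $f\in L^2(\lambda)$ is {\em $H$-compact over $\cC$} if for each $\ep>0$ there are $g_1,\ldots,g_m\in L^\infty(\lambda)$ with the following property: every $\gamma f$, $\gamma\in H$, is within $\ep$ in $L^2$ of $\sum_i1_{C_i}g_i$ for some $\cC$-measurable partition $\{C_i\}$. These functions form a closed subspace which contains $L^2(\cC)$ and is closed under pointwise maxima. So it equals $L^2(\cK(H))$ for a $\sigma$-algebra $\cK(H)\supseteq\cC$. We write $\cK(\tau)$ for $\cK(\langle\tau\rangle)$. The following are immediate from the definition.
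\begin{itemize}
\item[(K1)] $\cI(H)\subseteq\cK(H)$, and $\gamma\cK(H)=\cK(\gamma H\gamma^{-1})$ for every automorphism $\gamma$ of $(\Omega,\lambda)$ preserving $\cC$.
\item[(K2)] If $H'\le H$, then $\cK(H)\subseteq\cK(H')$, with equality when the index is finite.
\item[(K3)] Conditional expectation on an $H$-invariant $\sigma$-algebra containing $\cC$ preserves $H$-compactness.
\end{itemize}

\begin{lem}\label{lem:K}
Let $\tau\in\Gamma$.
\begin{enumerate}
\item If $\tau$ normalizes $H$, then $\cK(H)\cap\cK(\tau)=\cK(\langle H,\tau\rangle)$.
\item A bounded function $f$ is orthogonal to $L^2(\cK(\tau))$ if and only if
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N\|\E(f\cdot\tau^nf|\cC)\|_2^2=0.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $f$ be measurable for both $\sigma$-algebras, and let $g_1,\ldots,g_m$ approximate its $\tau$-orbit. This orbit lies in $L^2(\cK(H))$, so we may replace $g_i$ by $\E(g_i|\cK(H))$. Now approximate the $H$-orbit of each $g_i$ within $\ep/m$. This gives a finite family which approximates all $\gamma\tau^nf$, $\gamma\in H$, within $2\ep$. The reverse inclusion is (K2).

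(2) Let $R$ be the projection of $f\otimes f$ on the $\tau\times\tau$-invariant functions of $\Omega\times_\cC\Omega$. For bounded $g$ the mean ergodic theorem gives
$$\frac1N\sum_{n=1}^N\|\E(g\cdot\tau^nf|\cC)\|_2^2\longrightarrow\langle g\otimes g,R\rangle.$$
So the limit in the statement is $\|R\|_2^2$. Suppose $R=0$, and let $f'$ be $\tau$-compact with approximating functions $g_i$. Then
$$|\langle f',f\rangle|=|\langle\tau^nf',\tau^nf\rangle|\le\ep\|f\|_2+\sum_i\|\E(g_i\cdot\tau^nf|\cC)\|_2.$$
Averaging over $n$ shows that $\langle f',f\rangle=0$.

Conversely, let $f'$ be the conditional expectation of $R\cdot(1\otimes f)$ on the first coordinate. Approximate $R$ in $L^2$ by a finite sum $\sum_ia_i\otimes b_i$ of bounded functions. As $R$ is invariant, $\tau^nf'$ is close to $\sum_ia_i\E(b_i\cdot\tau^nf|\cC)$, uniformly in $n$. The coefficients are uniformly bounded and can be discretized, so $f'$ is $\tau$-compact. Finally $\langle f',f\rangle=\|R\|_2^2$.
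\end{proof}

\section{Invariant $\sigma$-algebras of nilpotent actions}\label{sec:inv}

In this section $\Gamma$ is a finitely generated torsion-free nilpotent group acting on $(\Omega,\lambda)$.

\subsection{Independence of compact extensions}

Fix a $\Gamma$-invariant $\sigma$-algebra $\cC$. All the algebras $\cK(\cdot)$ are taken over $\cC$. The first lemma lets us adjoin them one at a time, although $\cK(\tau)$ need not be invariant under the other elements.

\begin{lem}\label{lem:closure}
Let $M\le\Gamma$, and let $S\subseteq M$ be invariant under conjugation by $M$. Let $\mathscr Q$ be a class of $\sigma$-algebras such that $\cC\in\mathscr Q$ and $\mathscr Q$ is closed under joins of increasing sequences. Suppose that $\cE\vee\cK(\tau)\in\mathscr Q$ whenever $\tau\in S$ and $\cE\in\mathscr Q$ is $\tau$-invariant. Then $\cC\vee\bigvee_{\tau\in S}\cK(\tau)\in\mathscr Q$.
\end{lem}

\begin{proof}
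We prove the following by induction on $n$. If $\tau\in S$, if $\langle\tau\rangle=M_0\lhd M_1\lhd\cdots\lhd M_n\le M$, and if $\cE\in\mathscr Q$ is $M_n$-invariant, then
$$\cE\vee\bigvee_{g\in M_n}\cK(g\tau g^{-1})\in\mathscr Q.$$
For $n=0$ this is the hypothesis. For $n\ge1$, enumerate $M_n=\{g_1,g_2,\ldots\}$ and put
$$\cE_0=\cE,\qquad\cE_j=\cE_{j-1}\vee\bigvee_{g\in M_{n-1}}\cK(gg_j\tau g_j^{-1}g^{-1}).$$
Each $\cE_j$ is $M_{n-1}$-invariant. Conjugating the chain by $g_j$ gives a chain of length $n-1$ from $\langle g_j\tau g_j^{-1}\rangle$ to $M_{n-1}$. Thus $\cE_j\in\mathscr Q$ for all $j$, and so is their join.

Every cyclic subgroup of $M$ is subnormal. Starting from $\cC$, apply the statement with $M_n=M$ to the elements of $S$ in turn. The algebra obtained at each stage is $M$-invariant.
\end{proof}

\begin{prop}\label{prop:indep}
Let $L\le\Gamma$ be isolated, and suppose that $\cK(L')=\cC$ for every isolated $L'\supsetneq L$. Then every $\eta\in L^\infty(\cK(L))$ with $\E(\eta|\cC)=0$ is orthogonal to
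$$\cB(L):=\cC\vee\bigvee_{\tau\in\Gamma\setminus L}\cK(\tau).$$
\end{prop}

\begin{proof}
Take a chain $L=\Gamma_0\lhd\Gamma_1\lhd\cdots\lhd\Gamma_m=\Gamma$. We show by induction on $i$ that all such $\eta$ are orthogonal to $\cC\vee\bigvee_{\tau\in\Gamma_i\setminus L}\cK(\tau)$. This is trivial for $i=0$. Assume it for $i$.

Let $\cV$ be the set of products $\eta F_1\cdots F_s$, where $s\ge0$, $\eta$ is as in the statement, and $F_j\in L^\infty(\cK(\rho_j))$ with $\rho_j\in\Gamma_i\setminus L$. Let $\mathscr Q$ be the class of $\sigma$-algebras $\cE\supseteq\cC$ with $\cV\perp L^2(\cE)$. Then $\cC\in\mathscr Q$ by the inductive hypothesis. It suffices to verify the last hypothesis of Lemma \ref{lem:closure} for $M=\Gamma_{i+1}$ and $S=\Gamma_{i+1}\setminus\Gamma_i$.

So let $\tau\in S$, let $\cE\in\mathscr Q$ be $\tau$-invariant, and let $f=\eta F_1\cdots F_s\,e$ with $e\in L^\infty(\cE)$. We must show that $f\perp L^2(\cK(\tau))$. We have
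$$f\cdot\tau^nf=(\eta\cdot\tau^n\eta)\cdot\prod_j(F_j\cdot\tau^nF_j)\cdot(e\cdot\tau^ne).$$
The last factor is $\cE$-measurable. The function $\tau^nF_j$ is $\cK(\tau^n\rho_j\tau^{-n})$-measurable. By (N2), $\tau^n\rho_j\tau^{-n}\in\Gamma_i\setminus L$ for all but finitely many $n$. Note also that $\E(ve'|\cC)=0$ for all $v\in\cV$ and $e'\in L^\infty(\cE)$.

\medskip
\noindent{\bf Case I}: {\em $\tau$ does not normalize $L$.} By (N1) there is $\rho\in L$ with $\tau\rho\tau^{-1}\notin L$. By (N2), $\tau^n\rho\tau^{-n}\in\Gamma_i\setminus L$ for all but finitely many $n$, and $\tau^n\eta$ is measurable with respect to $\cK(\tau^n\rho\tau^{-n})$. Hence for all large $n$ the function $f\cdot\tau^nf$ lies in $\cV\cdot L^\infty(\cE)$, and $\E(f\cdot\tau^nf|\cC)=0$.

\medskip
\noindent{\bf Case II}: {\em $\tau$ normalizes $L$.} By Lemma \ref{lem:K}(1), (K2) and the assumption on $L$, we have $\cK(L)\cap\cK(\tau)=\cC$. By (K3), conditional expectation on $\cK(L)$ then maps $L^2(\cK(\tau))$ into $L^2(\cC)$. So $\eta\perp L^2(\cK(\tau))$. By Lemma \ref{lem:K}(2), the functions $c_n=\E(\eta\cdot\tau^n\eta|\cC)$ satisfy $\frac1N\sum_{n\le N}\|c_n\|_2^2\to0$. The function $\eta\cdot\tau^n\eta-c_n$ is $\cK(L)$-measurable and has zero conditional expectation on $\cC$. Hence $\|\E(f\cdot\tau^nf|\cC)\|_2=O(\|c_n\|_2)$ for large $n$.

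\medskip
In both cases Lemma \ref{lem:K}(2) gives $f\perp L^2(\cK(\tau))$, as required.
\end{proof}

\subsection{A criterion for determinism}

\begin{thm}\label{thm:local}
Let $(\Omega,\lambda,\Lambda)$ be an m.p.s. with $\Gamma$ normal in $\Lambda$. Let $K\le\Lambda$ and $\sigma\in\Gamma$, and let $\mathscr S$ be a family of subgroups of $\Gamma$. Assume:
\begin{itemize}
\item[$(*)$] if an isolated subgroup $L\le\Gamma$ contains $K\cap\Gamma$, contains a member of $\mathscr S$, and is normalized by a finite index subgroup of $K$, then $\sigma\in L$.
\end{itemize}
Let $D_0\in L^\infty(\lambda)$ and $D_j=\sigma^jD_0$. Suppose that every $D_j$, $j\in\Z$, is $K$-invariant and measurable with respect to $\bigvee_{H\in\mathscr S}\cI(H)$. Then $D_0$ is measurable with respect to the $\sigma$-algebra generated by $D_1,D_2,\ldots$.
\end{thm}

\begin{proof}
Let $\cW_n$ be the $\sigma$-algebra generated by the $D_j$ with $j\ge n$. Put $\cW=\bigvee_n\cW_n$, $\cW_\infty=\bigcap_n\cW_n$ and $\cH=L^2(\cW)\ominus L^2(\cW_\infty)$. It suffices to show that $\cH=0$. Suppose not.

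\medskip
\noindent{\em Step 1. Choice of $\cC$.} By Zorn's lemma there is a maximal $\Lambda$-invariant $\sigma$-algebra $\cC$ with $\cH\perp L^2(\cC)$. The algebras $\cK(\cdot)$ are now taken over this $\cC$.

Let $v\in\cH$ be bounded and let $v'=\E(v|\cW_{-m})$. Since $\sigma^nv'$ is $\cW_{n-m}$-measurable, the reverse martingale theorem gives
$$\|\E(v\cdot\sigma^nv'|\cW_\infty)\|_2\le\|v\|_\infty\|\E(v|\cW_{n-m})\|_2\longrightarrow0,\qquad n\to\infty.$$
Letting $m\to\infty$, we get $\|\E(v\cdot\sigma^nv|\cW_\infty)\|_2\to0$. The function $v\cdot\sigma^nv$ differs from its conditional expectation on $\cW_\infty$ by an element of $\cH$. Hence $\|\E(v\cdot\sigma^nv|\cC)\|_2\to0$ too. Bounded functions are dense in $\cH$, so Lemma \ref{lem:K}(2) gives
\begin{equation}\label{eq:perp}
\cH\perp L^2(\cK(\sigma)).
\end{equation}

\noindent{\em Step 2. An extension of $\cC$.} As $\cH\ne0$, we have $\cK(\{1\})\ne\cC$. Among the isolated subgroups $L\le\Gamma$ with $\cK(L)\ne\cC$, let $\mathscr L$ be the countable set of those of largest rank. Proposition \ref{prop:indep} applies to each $L\in\mathscr L$. By (N1), $\cK(L')\subseteq\cB(L)$ for every other $L'\in\mathscr L$.

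For a finite set $F\subseteq\mathscr L$, let $\cH_F$ be the closed span of the functions
$$c\prod_{L\in F}\eta_L,\qquad c\in L^\infty(\cC),\quad\eta_L\in L^\infty(\cK(L)),\quad\E(\eta_L|\cC)=0.$$
By Proposition \ref{prop:indep} these spaces are pairwise orthogonal. Their sum is $L^2(\cC')$, where $\cC'=\bigvee_{L\in\mathscr L}\cK(L)$. By (K1), $\cC'$ is $\Lambda$-invariant, and it is strictly larger than $\cC$. So by maximality there are $v\in\cH$ and $F$ such that the projection $v_F$ of $v$ on $\cH_F$ is non-zero.

\medskip
\noindent{\em Step 3. Every $L\in F$ contains $\sigma$.} The function $v$ is $K$-invariant, and $\kappa\cH_F=\cH_{\kappa F\kappa^{-1}}$. So $\|v_{\kappa F\kappa^{-1}}\|_2=\|v_F\|_2$ for all $\kappa\in K$. By Bessel's inequality the $K$-orbit of $F$ is finite. Therefore $L$ is normalized by a finite index subgroup of $K$.

Suppose that $L$ does not contain $K\cap\Gamma$, or that it contains no member of $\mathscr S$. By (K1) and (K2), $v$ is then $\cB(L)$-measurable. So is $vc\prod_{L'\in F\setminus\{L\}}\eta_{L'}$, which is therefore orthogonal to $\eta_L$. This gives $v_F=0$, a contradiction. Thus $(*)$ applies and $\sigma\in L$.

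\medskip
By Step 3, $\cH_F\subseteq L^2(\cK(\sigma))$. So \eqref{eq:perp} gives $\|v_F\|_2^2=\langle v,v_F\rangle=0$. This contradiction finishes the proof.
\end{proof}

\section{Polynomial Furstenberg joinings}\label{sec:join}

In this section $G=\Z^d$ is a standard group and $(X,\mu,G)$ is ergodic. We may assume that $X$ is a compact metric space on which $G$ acts by homeomorphisms.

\begin{de}
A map $\fu\in\cP(G\times G)$ is {\em full} if there is an integer $r\ne0$ such that either $\fu(g,1)=g^r$ for all $g$, or $\fu(1,g)=g^r$ for all $g$.
\end{de}

The aim of the section is the following.

\begin{thm}\label{thm:char}
If $\fu_1,\ldots,\fu_\ell$ are full and $f_1,\ldots,f_\ell\in L^\infty(\mu)$, then
$$D=\Av_{\bt\in G\times G}\prod_{i=1}^\ell\fu_i(\bt)f_i$$
is $\cZ$-measurable.
\end{thm}

\subsection{The joining and its symmetries}

Let $P=\cP(\Z)$, a group of polynomial sequences in $G$. Identify $P$ with a lattice through the coefficients. Our parameter space is the lattice
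$$V=\Z^{2d}\times\Z^{2d}\times P,\qquad\text{with points }(\bt,\bt',\fh).$$
Put $\cP=\cP(V)$ and $\Omega=X^{\cP}$. For $\fv\in\cP$ and a function $f$ on $X$, let $[\fv,f](\omega)=f(\omega_\fv)$.

\begin{de}
The {\em polynomial Furstenberg joining} is the measure $\lambda$ on $\Omega$ with
\begin{equation}\label{eq:lambda}
\int_\Omega\prod_{j}[\fv_j,f_j]\,d\lambda=\Av_{s\in V}\int_X\prod_j\fv_j(s)f_j\,d\mu
\end{equation}
for all finite families $\fv_j\in\cP$ and $f_j\in L^\infty(\mu)$.
\end{de}

By Theorem \ref{thm:walsh}, the averages over $s$ of the images of $\mu$ under $x\mapsto(\fv(s)^{-1}x)_{\fv\in\cP}$ converge weak$^*$. This gives \eqref{eq:lambda} for continuous $f_j$. All marginals equal $\mu$, so it extends to bounded $f_j$ by $L^1$-approximation.

An element $\fk\in\cP$ and an affine bijection $\kappa$ of $V$ permute the coordinates of $\Omega$ by
$$\fk[\fv,f]=[\fk\fv,f],\qquad\kappa[\fv,f]=[\fv\circ\kappa^{-1},f].$$
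The first preserves $\lambda$ because each $\fk(s)$ preserves $\mu$, and the second preserves $\lambda$ by (L3). We have $\kappa\fk\kappa^{-1}=\fk\circ\kappa^{-1}$, and
\begin{equation}\label{eq:fixed}
[\fv,f]\text{ is fixed by }\fv\kappa\fv^{-1}\text{ for every }\kappa.
\end{equation}

We use the following affine bijections of $V$.
\begin{itemize}
\item The group $S$ of the maps $(\bt,\bt',\fh)\mapsto(\bt+l(\fh),\bt'+l'(\fh),\fh)$, where $l,l':P\to\Z^{2d}$ are integer affine maps.
\item The group $SL_2(\Z)$, acting on the pair $(\bt,\bt')$.
\item The {\em shift} $\sigma$, given by $\sigma^{-1}(\bt,\bt',\fh)=(\bt,\bt',\fh(\cdot+1))$.
\end{itemize}
Both $\sigma$ and $SL_2(\Z)$ normalize $S$, and they commute with each other. Put
$$U=S\rtimes\langle\sigma\rangle,\qquad K=S\rtimes SL_2(\Z),\qquad\Gamma=\cP\rtimes U,\qquad\Lambda=\cP\rtimes\langle K,\sigma\rangle.$$
Then $\Gamma$ is normal in $\Lambda$, and $K\cap\Gamma=S$.

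In a suitable ordering of the coordinates, $U$ consists of unipotent triangular affine maps. So $U$ is finitely generated, torsion-free and nilpotent, and it acts unipotently on the polynomials of bounded degree. The weights define a central series of $\cP$ whose quotients are lattices of such polynomials. It follows that $\Gamma$ is finitely generated, torsion-free and nilpotent.

Finally, for $j\in\Z$ define $\fe_j\in\cP$ by $\fe_j(\bt,\bt',\fh)=\fh(j)$. Then $\sigma[\fe_j,f]=[\fe_{j+1},f]$, and $[\fe_j,f]$ is $K$-invariant.

\subsection{The limit function is deterministic}

\begin{lem}\label{lem:det}
For $D$ as in Theorem \ref{thm:char}, the function $[\fe_0,D]$ is measurable with respect to the $\sigma$-algebra generated by the $[\fe_j,D]$, $j\ge1$.
\end{lem}

\begin{proof}
For $1\le i\le\ell$, $j\in\Z$ and $\bc\in\Z^{2d}$, let $\fv_{i,j,\bc}=\fe_j\cdot\fu_i(\bt+\bc)\in\cP$. By \eqref{eq:lambda},
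$$\Big\|[\fe_j,D]-\E_{\bc\in\Phi_N}\prod_i[\fv_{i,j,\bc},f_i]\Big\|_{L^2(\lambda)}\le\sup_{\bt}\Big\|D-\E_{\bc\in\Phi_N}\prod_i\fu_i(\bt+\bc)f_i\Big\|_{L^2(\mu)},$$
and the right side tends to $0$ by (L1). Let $\mathscr S$ consist of the groups $\fv U\fv^{-1}$ with $\fv=\fv_{i,j,\bc}$. By \eqref{eq:fixed}, every $[\fe_j,D]$ is measurable with respect to $\bigvee_{H\in\mathscr S}\cI(H)$. In view of Theorem \ref{thm:local}, it remains to check $(*)$.

Let $L\le\Gamma$ be isolated and normalized by a finite index subgroup of $K$. Suppose that $L$ contains $S$ and $\fv U\fv^{-1}$, where $\fv=\fe_j\cdot\fu(\bt+\bc)$ and $\fu$ is full. Choose $r\ne0$ and a linear map $l:P\to\Z^{2d}$ with $\fu(l(\fh))=\fh(j)^r$. Let $\kappa\in S$ be such that $\kappa^{-1}$ adds $l(\fh)$ to $\bt$. Then $L$ contains
$$(\fv\kappa\fv^{-1})\kappa^{-1}=\fe_j\cdot\fu(\bt+\bc)\,\fu(\bt+\bc+l(\fh))^{-1}\cdot\fe_j^{-1}.$$
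Conjugating by a translation in $S$, we may take $\bc=0$ in this element. For $\alpha,\beta\in\Z$ put
$$\phi(\alpha,\beta)=\fe_j\cdot\fu(\alpha\bt+\beta\bt')\,\fu(\alpha\bt+\beta\bt'+l(\fh))^{-1}\cdot\fe_j^{-1}\in\cP.$$
We have shown that $\phi(1,0)\in L$. Hence $\phi(\alpha,\beta)\in L$ whenever $(\alpha,\beta)$ is the first row of a matrix in a certain finite index subgroup of $SL_2(\Z)$. For some $q\in\N$ these rows include $(1+bc,b)$ for all $b,c\in q\Z$, so they are Zariski dense in $\Q^2$. The coefficients of $\phi(\alpha,\beta)$ are polynomials in $\alpha,\beta$. By (N2), applied to $L\cap\cP$, we get $\phi(0,0)\in L$.

Since $\fu(0)$ is the identity, $\phi(0,0)=\fe_j^{-r}$. As $L$ is isolated, $\fe_j\in L$. The shift $\sigma$ commutes with $\fu(\bt+\bc)$, so $L$ also contains $\fv\sigma\fv^{-1}=\fe_j\sigma\fe_j^{-1}$. Hence $\sigma\in L$.
\end{proof}

\subsection{The shift relative to the nilfactor}

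The next lemma plays the role of the Bernoulli part in the structure theorem of \cite{HSY}.

\begin{lem}\label{lem:CS}
Let $n\in\N$ and $f_0,\ldots,f_n\in L^\infty(\mu)$. If $\E(f_0|\cZ)=0$, then
$$\int_\Omega\prod_{j=0}^n[\fe_j,f_j]\,d\lambda=0.$$
\end{lem}

\begin{proof}
Assume that $|f_j|\le1$ for all $j$. Let $\nu$ be the law of $(\omega_{\fe_j})_{0\le j\le n}$ on $X^{n+1}$, and regard $f_j$ as a function of the $j$-th coordinate. Let $\fk\in P$ act on $X^{n+1}$ by $\fk(0)\times\cdots\times\fk(n)$. The substitution $\fh\mapsto\fh\fk$ is triangular, so by (L3) this action preserves $\nu$.

Put $H=G(n!)$ and $Q=\{\fk\in P:\fk(0)\in H\}$. For $1\le j\le n$ put $Q_j=\{\fk\in Q:\fk(j)=1\}$. The group $Q_j$ is normal in $Q$ and fixes $f_j$. Evaluation at $0$ maps $Q_j$ onto $H$, as the sequences $\fk(i)=g^{j-i}$ show.

We define groups $Q^{[m]}\le Q^{2^m}$ containing the diagonal, and $Q^{[m]}$-invariant measures $\nu^{[m]}$, for $0\le m\le n$. Start from $Q^{[0]}=Q$ and $\nu^{[0]}=\nu$. Let $R_m$ be the normal closure in $Q^{[m]}$ of the diagonal copy of $Q_{m+1}$, and put
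$$Q^{[m+1]}=\{(p,p')\in Q^{[m]}\times Q^{[m]}:p^{-1}p'\in R_m\},\qquad\nu^{[m+1]}=\nu^{[m]}\times_{\cI(R_m)}\nu^{[m]}.$$
Let
$$I_m=\int\Big(f_0\prod_{j>m}f_j\Big)^{\otimes2^m}d\nu^{[m]}.$$
Since $R_m\subseteq Q_{m+1}^{2^m}$, it fixes $f_{m+1}^{\otimes2^m}$. Conditioning on $\cI(R_m)$ and applying the Cauchy--Schwarz inequality gives $I_m^2\le I_{m+1}$.

Now project everything to the $0$-th coordinate. By induction on $m$, the group $Q^{[m]}$ maps onto $H^{[m]}$, the group $R_m$ maps onto the normal closure $H_+^{[m]}$ of the diagonal, and $\nu^{[m]}$ maps to the cube measure $\mu^{[m]}$ of $H$. For the last assertion we use that, by the mean ergodic theorem, conditional expectation on invariant sets commutes with passing to a factor. Hence $|I_0|^{2^n}\le I_n=\HK{f_0}_{n,H}^{2^n}$, which vanishes by \eqref{eq:Z}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Let $f$ be bounded with $\E(f|\cZ)=0$. By Lemma \ref{lem:CS}, $[\fe_0,f]$ is orthogonal to every square integrable function of the coordinates $\omega_{\fe_j}$, $j\ge1$. By Lemma \ref{lem:det}, $[\fe_0,D]$ is such a function. So
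$$\int_XfD\,d\mu=\int_\Omega[\fe_0,f]\,[\fe_0,D]\,d\lambda=0.$$
Taking $f=D-\E(D|\cZ)$ gives the theorem.
\end{proof}

\section{Polynomial orbits in nilsystems}\label{sec:nil}

We keep the assumptions of Section \ref{sec:join}.

\subsection{Continuity of the limit}

\begin{lem}\label{lem:cont}
Let $(Y,m_Y)$ be an ergodic $G(q)$-nilsystem. Let $\fu_1,\ldots,\fu_\ell$ be polynomial maps from $\Z^m$ to $G$ with values in $G(q)$, and let $\phi_1,\ldots,\phi_\ell\in C(Y)$. Then $\Av_\bt\prod_j\fu_j(\bt)\phi_j$ agrees almost everywhere with a continuous function.
\end{lem}

\begin{proof}
Fix $y_*\in Y$. Let $\nu$ be the limit distribution in $Y^{\ell+1}$ of the polynomial orbit
$$(\bt,h)\longmapsto\big(h^qy_*,\ \fu_1(\bt)^{-1}h^qy_*,\ \ldots,\ \fu_\ell(\bt)^{-1}h^qy_*\big),\qquad(\bt,h)\in\Z^m\times G.$$
By Theorem \ref{thm:leib} we may average over $h$ first, and $h^qy_*$ equidistributes with respect to $m_Y$. So the $0$-th marginal of $\nu$ is $m_Y$, and the function in the statement is $\E_\nu(\Phi|y_0)$, where $\Phi=1\otimes\phi_1\otimes\cdots\otimes\phi_\ell$.

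By Theorem \ref{thm:leib}, $\nu$ is a finite convex combination, with positive weights, of measures $\nu'$, each invariant under a Lie group $M$ and carried by a compact $M$-orbit. Write $u_0$ for the $0$-th coordinate of $u\in M$. The $0$-th marginal of $\nu'$ is absolutely continuous and is carried by a compact orbit $Y'\subseteq Y$ of $M$. An orbit of positive measure has full dimension, so $Y'$ is open as well as closed. A homogeneous space has at most one invariant probability measure, so this marginal is the normalized restriction of $m_Y$ to $Y'$. It therefore suffices to show that $\phi=\E_{\nu'}(\Phi|y_0)$ has a continuous version on $Y'$.

By $M$-invariance,
$$\|\phi\circ u_0-\phi\|_{L^\infty(Y')}\le\|\Phi\circ u-\Phi\|_\infty\longrightarrow0\qquad\text{as }u\to1\text{ in }M.$$
So $\phi$ is an $L^\infty$-limit of functions $y\mapsto\int_M\rho(u)\phi(u_0y)\,du$ with $\rho\in C_c(M)$. These are continuous on $Y'$, because $M$ acts transitively on it.
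\end{proof}

Call a function on $X$ {\em distal} if it agrees almost everywhere with $\phi\circ\pi$, where $\pi$ is an equivariant measurable map to a distal t.d.s. $(Z,G)$ and $\phi\in C(Z)$. A countable product of distal systems is distal. So countably many distal functions can be realized with the same $\pi$, and an $L^\infty$-limit of distal functions is distal.

\begin{lem}\label{lem:distal}
Every nilfunction is distal.
\end{lem}

\begin{proof}
A nilfunction has the form $\phi\circ\pi_0$, where $\pi_0$ is an $H$-equivariant map to a finite disjoint union $Z_0$ of $H$-nilsystems, $H=G(q)$, and $\phi$ is continuous. Let
$$Z=\{\zeta\in Z_0^G:\zeta(hg)=h\zeta(g)\text{ for all }h\in H,\ g\in G\},\qquad(g'\zeta)(g)=\zeta(gg').$$
The map $\pi(x)=(\pi_0(gx))_{g\in G}$ is $G$-equivariant, and $\pi_0$ is one of its coordinates. For $h\in H$ we have $(h\zeta)(g)=(ghg^{-1})\zeta(g)$. So $H$ acts distally on $Z$. As $H$ has finite index, so does $G$.
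\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Write $D=\Av_\bt\prod_{j=1}^{2k}\fu_j(\bt)F_j$. Here $\bt=(g,h)$, the $F_j$ are the functions $f_i$ and $f_i'$, and the $\fu_j$ are the maps $g^{-i}$ and $g^{-i}h^{-1}$ for $1\le i\le k$. Put $\fu_0=1$ and assume that $|F_j|\le1$.

For distinct $j,j'\in\{0,\ldots,2k\}$ the map $\fu_j^{-1}\fu_{j'}$ is full. Indeed, if exactly one of the two maps involves $h$, set $g=1$; otherwise set $h=1$. For bounded $F_0$ and $1\le j\le 2k$,
$$\int F_0D\,d\mu=\int F_j\cdot\Av_\bt\prod_{0\le j'\le2k,\ j'\ne j}\big(\fu_j^{-1}\fu_{j'}\big)(\bt)F_{j'}\,d\mu.$$
By Theorem \ref{thm:char} this vanishes if $\E(F_j|\cZ)=0$. So we may replace every $F_j$ by $\E(F_j|\cZ)$.

By \eqref{eq:ac} and (L2), for each $j$ we have
$$|D|\le\Av_\bt\fu_j(\bt)|F_j|\le k^d\|F_j\|_1\quad\text{almost everywhere}.$$
Each $F_j$ is an $L^1$-limit of nilfunctions bounded by $1$. By multilinearity, the corresponding limits converge to $D$ in $L^\infty$. So we may assume that the $F_j$ are nilfunctions, with a common value of $q$.

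Split the average into the classes $\bt=\bc+q\bt'$ modulo $q$. On such a class,
$$\fu_j(\bt)F_j=\big(\fu_j(\bc+q\bt')\fu_j(\bc)^{-1}\big)\big(\fu_j(\bc)F_j\big).$$
The first bracket is polynomial in $\bt'$ with values in $G(q)$. The second is a nilfunction for the same $q$. On each ergodic component of $G(q)$, realize all these nilfunctions on one nilsystem and apply Lemma \ref{lem:cont}. This shows that $D$ is a nilfunction, and Lemma \ref{lem:distal} finishes the proof. \qed

\section{Infinite product sets}\label{sec:prod}

We prove the following dynamical form of Theorem \ref{thmA}.

\begin{thm}\label{thm:dyn}
Let $G$ be an infinite standard group and let $(X,G)$ be a zero-dimensional t.d.s. Let $a\in X$, let $\mu$ be an ergodic measure carried by $\overline{Ga}$, and let $E$ be a clopen set with $\mu(E)>0$. Then for each $k\in\N$ there are $t\in G$ and distinct $b_1,b_2,\ldots\in G$ such that
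$$t\,b_{i_1}\cdots b_{i_r}\,a\in E\qquad\text{for all }1\le r\le k\text{ and }i_1<\cdots<i_r.$$
\end{thm}

We fix these data, with $k\ge2$, until the theorem is proved.

\subsection{The measure $\mu^{(k)}$}

Let $\mu^{(k)}$ be the measure on $X^{k+1}$, with coordinates $x_0,\ldots,x_k$, defined by
$$\int f_0\otimes\cdots\otimes f_k\,d\mu^{(k)}=\Av_{g\in G}\int_X\prod_{i=0}^kf_i(g^ix)\,d\mu(x).$$
Applying (L3) to $g\mapsto hgh^{-1}$ shows that $\mu^{(k)}$ is invariant under the diagonal action of $G$. Let $\cJ$ be the $\sigma$-algebra of invariant sets that depend only on $x_1,\ldots,x_k$. For a bounded function $F$ of $x_1,\ldots,x_k$, put $\widehat F=\E(F|\cJ)$. This is the $L^2(\mu^{(k)})$-limit of $\E_{h\in\Psi_N}F(hx_1,\ldots,hx_k)$.

\begin{lem}\label{lem:muk}
\begin{enumerate}
\item $\mu^{(k)}(X\times E^k)>0$.
\item If $F=f_1\otimes\cdots\otimes f_k$ with $f_i$ bounded, then
$$\E_{h\in\Psi_N}F(hx_0,\ldots,hx_{k-1})\longrightarrow\widehat F(x_1,\ldots,x_k)\quad\text{in }L^2(\mu^{(k)}).$$
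\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\delta=\mu(E)$ and $c(g)=\mu(\bigcap_{i=1}^kg^{-i}E)$. By Szemer\'edi's theorem \cite{Sz} there is $M$ such that every subset of $\{1,\ldots,M\}$ of density at least $\delta/2$ contains a $k$-term progression. For any $g$, the set $\{n\le M:g^nx\in E\}$ has such density for a set of $x$ of measure at least $\delta/2$. Hence $\sum_{n=1}^Mc(g^n)\ge\delta/(2M)$. Since $g^n=ng$ runs through a sublattice of index $n^d$, we have $\Av_gc(g^n)\le n^d\Av_gc(g)$. So $\Av_gc(g)>0$.

(2) The averages converge by the mean ergodic theorem. By (L2), the inner product of the limit with a product function $\Phi$ on $X^{k+1}$ is
$$\Av_{g,h}\int_X\Phi(x,gx,\ldots,g^kx)\prod_{i=1}^kf_i(hg^{i-1}x)\,d\mu(x).$$
The substitution $(g,h)\mapsto(g,hg)$ is triangular and turns $hg^{i-1}$ into $hg^i$. So by (L3) this equals $\int\Phi\widehat F\,d\mu^{(k)}$.
\end{proof}

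\subsection{A continuous disintegration}

Let $\mathfrak A\subseteq L^\infty(\mu^{(k)})$ be the linear span of the functions $F\psi$, where $F$ is a locally constant function of $x_1,\ldots,x_k$ and $\psi\in L^\infty(\cJ)$. This is an algebra, invariant under the diagonal action.

\begin{prop}\label{prop:theta}
There are a distal t.d.s. $(Z,G)$, an equivariant measurable map $\pi:X\to Z$ with $\supp\pi_*\mu=Z$, and a positive linear map $\Theta:\mathfrak A\to C(Z)$ such that
$$\E_{\mu^{(k)}}(\Phi|x_0)=\Theta(\Phi)(\pi(x_0)),\qquad\Theta(\Phi\circ g)=\Theta(\Phi)\circ g\qquad(\Phi\in\mathfrak A,\ g\in G).$$
Moreover, $\Theta(\psi)$ is the constant $\int\psi\,d\mu^{(k)}$ for every $\psi\in L^\infty(\cJ)$.
\end{prop}

\begin{proof}
Let $F=\bigotimes_if_i$ and $F'=\bigotimes_if_i'$ be indicators of clopen boxes in $X^k$. By (L2), $\E(F\widehat{F'}|x_0)$ is the function $D$ of Theorem \ref{thmB}. There are countably many such pairs. So all these functions are continuous on one distal system $Z$, and we replace $Z$ by the support of $\pi_*\mu$.

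For $\psi\in L^\infty(\cJ)$ the function $\E(\psi|x_0)$ is $G$-invariant, hence constant by ergodicity. Applied to $|\psi|$, this gives
$$\|\E(F\psi|x_0)\|_\infty\le\|\psi\|_1.$$
The span of the functions $\widehat{F'}$ is dense in $L^1(\cJ)$. So $\E(F\psi|x_0)$ is an $L^\infty$-limit of continuous functions of $\pi(x_0)$, and is itself such a function. Since $\pi_*\mu$ has full support, $\Theta(\Phi)$ is uniquely determined. For the same reason positivity and equivariance, which hold almost everywhere, hold everywhere.
\end{proof}

Let $\widetilde\mu$ be the image of $\mu$ under $x\mapsto(x,\pi(x))$. By Lemma \ref{lem:lift} we may fix $z_0\in Z$ with
\begin{equation}\label{eq:z0}
\supp\widetilde\mu\subseteq\overline{G(a,z_0)}.
\end{equation}
Define a positive functional on $\mathfrak A$ by $\theta(\Phi)=\Theta(\Phi)(z_0)$, so that $\theta(1)=1$. For clopen sets $E_1,\ldots,E_k$ we write $\theta(E_1\times\cdots\times E_k)$ for its value on the indicator function. It stands in for the fibre of $\mu^{(k)}$ over the single point $a$.

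\begin{prop}\label{prop:prog}
Let $E_1,\ldots,E_k$ be clopen sets with $\theta(E_1\times\cdots\times E_k)>0$. Then there are infinitely many $g\in G$ such that $ga\in E_1$ and
$$\theta\big((E_1\cap g^{-1}E_2)\times\cdots\times(E_{k-1}\cap g^{-1}E_k)\times E_k\big)>0.$$
\end{prop}

\begin{proof}
Let $F$ be the indicator of $E_1\times\cdots\times E_k$.

\medskip
\noindent{\em Step 1. $\theta(F\widehat F)>0$.} The set $\{\widehat F=0\}$ belongs to $\cJ$, so $F$ vanishes almost everywhere on it. Hence, for $\ep>0$,
$$F\widehat F\ge\ep\big(F-1_{\{0<\widehat F<\ep\}}\big)\quad\text{almost everywhere}.$$
By Proposition \ref{prop:theta},
$$\theta(F\widehat F)\ge\ep\big(\theta(F)-\mu^{(k)}(0<\widehat F<\ep)\big),$$
which is positive for small $\ep$. Put $\delta=\theta(F\widehat F)$.

\medskip
\noindent{\em Step 2. Transfer to the point $a$.} For $g\in G$ and $x\in X$, let $B_g(x)\in\mathfrak A$ be the function
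$$(x_1,\ldots,x_k)\longmapsto F(gx,gx_1,\ldots,gx_{k-1}).$$
It depends on $x$ in a locally constant way. So for every finite non-empty $\Psi\subseteq G$ the function
$$e_\Psi(x,z)=\Theta\Big(\big(\E_{g\in\Psi}B_g(x)-\widehat F\big)^2\Big)(z)$$
is continuous on $X\times Z$. We have $B_g(hx)\circ h=B_{gh}(x)$ and $\widehat F\circ h=\widehat F$. By the equivariance of $\Theta$,
\begin{equation}\label{eq:e}
e_\Psi(hx,hz)=e_{\Psi h}(x,z)\qquad\text{for all }h\in G.
\end{equation}
Moreover, by Lemma \ref{lem:muk}(2),
$$\int e_{\Psi_N}\,d\widetilde\mu=\big\|\E_{g\in\Psi_N}F(gx_0,\ldots,gx_{k-1})-\widehat F\big\|_{L^2(\mu^{(k)})}^2\longrightarrow0.$$
So for large $N$ the open set $\{e_{\Psi_N}<\delta^2/4\}$ meets $\supp\widetilde\mu$. By \eqref{eq:z0} and \eqref{eq:e} there is $h_N\in G$ with $e_{\Psi_Nh_N}(a,z_0)<\delta^2/4$.

\medskip
\noindent{\em Step 3. Conclusion.} The Cauchy--Schwarz inequality for $\theta$ now gives
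$$\E_{g\in\Psi_Nh_N}\theta\big(F\cdot B_g(a)\big)\ge\theta(F\widehat F)-\delta/2=\delta/2.$$
Each term lies in $[0,1]$, so at least $\delta|\Psi_N|/2$ of them are positive, and $|\Psi_N|\to\infty$. Finally, $F\cdot B_g(a)$ is $1_{E_1}(ga)$ times the indicator of the box in the statement.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dyn}}

By Lemma \ref{lem:muk}(1), the continuous non-negative function $\Theta(1_{E^k})$ is not identically zero. By \eqref{eq:z0} the orbit of $z_0$ is dense in $Z$. So there is $t\in G$ with
$$\theta\big((t^{-1}E)^k\big)=\Theta(1_{E^k})(tz_0)>0.$$
Put $E_j^{(1)}=t^{-1}E$ for $1\le j\le k$. Suppose that $b_1,\ldots,b_{n-1}$ and a clopen box $\prod_jE_j^{(n)}$ of positive $\theta$-measure have been chosen. Proposition \ref{prop:prog} gives $b_n\notin\{b_1,\ldots,b_{n-1}\}$ such that $b_na\in E_1^{(n)}$ and the box with sides
$$E_j^{(n+1)}=E_j^{(n)}\cap b_n^{-1}E_{j+1}^{(n)}\quad(j<k),\qquad E_k^{(n+1)}=E_k^{(n)}$$
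again has positive $\theta$-measure.

We claim that
$$b_{i_1}\cdots b_{i_s}E_j^{(n)}\subseteq t^{-1}E\qquad\text{whenever }s\ge0,\ i_1<\cdots<i_s<n\text{ and }j+s\le k.$$
This is clear for $n=1$. To pass from $n$ to $n+1$, use $b_nE_j^{(n+1)}\subseteq E_{j+1}^{(n)}$ if $i_s=n$, and $E_j^{(n+1)}\subseteq E_j^{(n)}$ otherwise.

Taking $j=1$ and using $b_na\in E_1^{(n)}$, we get $t\,b_{i_1}\cdots b_{i_s}b_n\,a\in E$ for all $s\le k-1$ and $i_1<\cdots<i_s<n$. \qed

\subsection{Proof of Theorem \ref{thmA}}

Let $G$ act on $X=\{0,1\}^G$ by $(gx)(h)=x(hg)$. Put $a=1_A$ and $E_0=\{x:x(1)=1\}$, so that $ga\in E_0$ exactly when $g\in A$. Take a weak$^*$ limit point of $\E_{g\in\Phi_N}\delta_{ga}$ along a left F{\o}lner sequence on which $A$ has positive density. This gives a $G$-invariant measure $\mu_0$ on $\overline{Ga}$ with $\mu_0(E_0)>0$.

Let $G_0$ be a standard subgroup of finite index. The set $\overline{Ga}$ is a finite union of translates of $\overline{G_0a}$. So there is $s\in G$ with $\mu_0(s^{-1}E_0\cap\overline{G_0a})>0$. Restrict $\mu_0$ to $\overline{G_0a}$ and choose a $G_0$-ergodic component $\mu$ with $\mu(s^{-1}E_0)>0$. Theorem \ref{thm:dyn}, applied to $G_0$ and $E=s^{-1}E_0$, gives $t$ and $b_1,b_2,\ldots$ with
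$$(st)\,b_{i_1}\cdots b_{i_r}\in A\qquad\text{for all }1\le r\le k\text{ and }i_1<\cdots<i_r.$$
This is the assertion of Theorem \ref{thmA}. \qed

\begin{rem}\label{rem:sub}
Let $G$ be standard. Its subgroups of infinite index have countably many left cosets $C_1,C_2,\ldots$, each of zero density along $\{\Psi_N\}$. Choose $N_1<N_2<\cdots$ such that $C_1\cup\cdots\cup C_j$ has density less than $1/j$ in $\Psi_N$ for all $N\ge N_j$. Then
$$A=G\setminus\bigcup_j(C_j\setminus\Psi_{N_j})$$
has density one and meets every $C_j$ in a finite set. For this $A$, any sequence $(b_n)$ as in Theorem \ref{thmA} must generate a subgroup of finite index. So if $G$ is not abelian, the $b_n$ cannot be chosen in an abelian subgroup.
\end{rem}

\section{Questions}

Section \ref{sec:prod} uses the structure of the group mainly through Theorems \ref{thm:walsh} and \ref{thmB}. Nilpotency enters the proof of Theorem \ref{thmB} through the subnormal chains of Section \ref{sec:inv}, which are not available in solvable groups.

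\begin{ques}
Does Theorem \ref{thmA} hold in every infinite polycyclic group?
\end{ques}

Our argument places the function $D$ in the join of all nilfactors. Since it rests on Zorn's lemma, it gives no bound on the step.

\begin{ques}
In Theorem \ref{thmB}, what is the least $s$, in terms of $k$ and $G$, such that $D$ is always measurable with respect to an inverse limit of $s$-step nilsystems?
\end{ques}

\end{document}
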